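# Optimal variance estimation for every design

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to constant factors, the minimax risk for estimating the residual variance in nonparametric regression, for every sample size, every Hölder smoothness $s$ and every configuration of design points in $[0,1]^d$. The risk is of order $\min_k(k^{-1}+\rho_{(k)}^4)$, where $\rho_{(k)}$ is the $k$th smallest leave-one-out interpolation error of the design. We also determine the order of its excess over the risk with a known mean function, which gives the optimal second order term for every design. It follows that the semiparametric efficiency bound is attainable if and only if the design occupies $o(n)$ cubes of side $n^{-1/(4s)}$. The upper bounds need only four moments, and the lower bounds hold for normal errors. For random designs with $s>1$ and $d>4s$, we show that the mean squared error $n^{-4(s+1)/(d+4)}$, recently obtained under two-sided density bounds, is attainable under every covariate distribution. When the density is bounded, it is the exact minimax rate conditional on the design.

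## 1. Introduction

Suppose that we observe
$$
y_i=g(x_i)+\varepsilon_i,\qquad x_i\in[0,1]^d,\quad i=1,\dots,n, \tag{1}
$$
where $n\ge2$, the mean function $g$ has smoothness $s>0$, and the errors are independent copies of a variable $\varepsilon$ with mean zero and variance $\sigma^2$. The design points are arbitrary and may be repeated. Confidence bands, tests of fit and rules for choosing smoothing parameters all require an estimate of $\sigma^2$. We ask how accurate such an estimate can be for the design at hand.

Most of the existing theory concerns regular designs. Difference-based estimators were developed by Rice [16], Gasser, Sroka and Jennen-Steinmetz [7] and Hall, Kay and Titterington [10]. Hall and Marron [11] studied first and second order optimality of a residual-based estimator in one dimension. Tong and Wang [21] proposed regressing squared differences on squared distances. For $x_i=i/n$ and $s=2$, Tong, Ma and Wang [20] showed that this estimator attains the semiparametric efficiency bound $\operatorname{var}(\varepsilon^2)/n$. They compared efficient estimators through their second order terms, and emphasized the need for methods on general domains. On a regular $d$-dimensional grid, the minimax mean squared error is of order $\max(n^{-1},n^{-4s/d})$; see Spokoiny [19], Munk et al. [14], Wang et al. [22] and Cai, Levine and Wang [3].

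Irregular designs can be much more informative than a grid. For random designs with $s\le1$ and $d>4s$, close pairs give the faster rate $n^{-8s/(d+4s)}$ [17, 18]. The case $s>1$ was a long-standing question of Robins. For densities bounded above and away from zero, Aronow and Lopatto [1] and Dobriban et al. [4] recently obtained the rate $n^{-4(s+1)/(d+4)}$, and [1] proved that the exponent is optimal. The lower bounds in this literature are each built for one type of design. To our knowledge, the minimax rate for a general design was not known even when $d=1$.

To state the problem, let $m=\lceil s\rceil-1$ and let $D=\binom{d+m}{d}$ be the dimension of the space of polynomials of degree at most $m$. For functions on $\mathbb R^d$, put
$$
\|g\|_s=\max\Big\{\max_{|\beta|\le m}\|\partial^\beta g\|_\infty,\ \max_{|\beta|=m}\sup_{x\ne x'}\frac{|\partial^\beta g(x)-\partial^\beta g(x')|}{|x-x'|^{s-m}}\Big\}.
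$$
We assume that $g$ belongs to $\mathcal G=\{a+g_0: a\in\mathbb R,\ \|g_0\|_s\le L\}$. Let $\gamma_4=\mathrm E(\varepsilon^4)/\sigma^4$ and fix $\gamma_0\in(1,2]$. The minimax risk of the design is
$$
R=\inf_T\ \sup\ \frac{\mathrm E(T-\sigma^2)^2}{\operatorname{var}(\varepsilon^2)}. \tag{2}
$$
The infimum is over all estimators. The supremum is over $g\in\mathcal G$ and all error laws with $\sigma\ge1$ and $\gamma_0\le\gamma_4<\infty$. A lower bound on $\sigma$ is needed because the loss is relative, and its value is a choice of units. Let $R_N\le R$ be the same quantity with the errors restricted to be normal. On this scale the efficiency bound is $1/n$, and the minimax risk with normal errors and known $g$ is $1/(n+2)$.

Unless stated otherwise, the positive constants $c$ and $C$, and those implied by $\asymp$, depend only on $(s,d,L,\gamma_0)$. They never depend on $n$ or on the design.

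In this paper we find the orders of both $R$ and $R-1/(n+2)$. Section 2 introduces the estimator. Section 3 gives the minimax rate, using the finiteness principle of Whitney extension theory. Section 4 gives the second order term and a necessary and sufficient condition for efficiency. Section 5 treats random designs, and Section 6 closes with examples.

## 2. Projection estimator

Let $\mathbf y=(y_1,\dots,y_n)^T$ and $\mathbf 1=(1,\dots,1)^T$, and let $\mathbf e_i$ be the $i$th coordinate vector. The set of possible mean vectors is
$$
K=\{(g(x_1),\dots,g(x_n))^T:g\in\mathcal G\}.
$$
Call an orthogonal projection $P$ of $\mathbb R^n$ a *contrast projection* if it has rank $r\ge1$ and $P\mathbf 1=0$. For such $P$, define
$$
\hat\sigma_P^2=\frac{\mathbf y^TP\mathbf y}{r},\qquad b(P)=\sup_{\mathbf u\in K}|P\mathbf u|^2,\qquad \Delta(P)=\frac1r-\frac1n+\frac{b(P)^2}{r^2}.
$$

**Theorem 1.** *For every contrast projection, and every mean function and error law allowed in (2),*
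$$
\mathrm E(\hat\sigma_P^2-\sigma^2)^2-\frac{\operatorname{var}(\varepsilon^2)}n=\mathrm E\Big(\hat\sigma_P^2-\frac1n\sum_{i=1}^n\varepsilon_i^2\Big)^2\le C\operatorname{var}(\varepsilon^2)\,\Delta(P),
$$
*where $C$ depends only on $\gamma_0$. If the errors are only independent, with mean zero, any common variance $\sigma^2$ and fourth moments at most $M$, then $\mathrm E(\hat\sigma_P^2-\sigma^2)^2\le C_M\{n^{-1}+\Delta(P)\}$.*

The proof is given in Appendix A. Put $\Delta=\inf_P\Delta(P)$, and let $\hat\sigma^2$ denote $\hat\sigma_P^2$ for a choice of $P$ with $\Delta(P)\le2\Delta$. Since $b(P)$ is continuous in $P$ and in the design, we can choose $P$ measurably from a countable dense set. The choice does not involve the responses, and using an incorrect value of $L$ affects only constants. We show that $\hat\sigma^2$ is optimal in rate, at both orders, among all estimators.

## 3. The optimal rate for estimating $\sigma^2$

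Define the *leave-one-out interpolation error* of the $i$th observation by
$$
\rho_i=\max\{t\ge0:t\mathbf e_i\in K\}=\max\{|g(x_i)|:g\in\mathcal G,\ g(x_j)=0\text{ for all }j\ne i\}.
$$
It measures how well $g(x_i)$ is determined by noiseless values at the other design points. In particular, $\rho_i=0$ at a replicated point. Let $\rho_{(1)}\le\dots\le\rho_{(n)}$ be the ordered values, and put
$$
\Gamma=\min_{1\le k\le n}\Big\{\frac1k+\rho_{(k)}^4\Big\}.
$$

The quantities $R$, $\Delta$ and $\Gamma$ depend on the model only through $K$, so we can treat general domains at the same time. Let $K=K_0+\mathbb R\mathbf 1$, where $K_0\subset\mathbb R^n$ is compact, convex and symmetric about zero. For $S\subset\{1,\dots,n\}$, a subscript $S$ denotes restriction to the coordinates in $S$. We call $K$ *$(\kappa,A)$-local* if
$$
\mathbf u_S\in K_S\ \text{ for all } |S|\le\kappa\quad\Longrightarrow\quad \mathbf u\in AK .
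$$

**Theorem 2.** (i) *If $K$ is $(\kappa,A)$-local, then $n^{-1}+\Delta\le C\Gamma$ and $R\asymp\min(1,\Gamma)$, with constants depending only on $(\kappa,A,\gamma_0)$.*

(ii) *For the Hölder class $\mathcal G$ and every design in $[0,1]^d$,*
$$
R_N\asymp R\asymp n^{-1}+\Delta\asymp\Gamma .
$$

The proof is given in Appendix B. It constructs a suitable $P$ as the projection onto the span of a family of differences, each involving a bounded number of observations. These are the residuals from predicting the best determined points by a few others, in the spirit of [7]. Thus differences of bounded order suffice for the optimal rate on every design.

Theorem 2 also settles when root-$n$ estimation is possible. Along a sequence of designs, $R=O(1/n)$ if and only if a fixed positive fraction of the $\rho_i$ are $O(n^{-1/4})$.

Part (i) covers the general domains discussed in [20, 21] when the mean is Lipschitz. For $L$-Lipschitz functions on any metric space, $K=\{\mathbf u:|u_i-u_j|\le L\operatorname{dist}(x_i,x_j)\text{ for all }i,j\}$. This set is $(2,1)$-local, and $\rho_i$ is $L$ times the nearest neighbor distance of $x_i$. The constants then depend on neither $L$ nor the space.

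## 4. The optimal second order term and the efficiency bound

When $\Gamma\asymp1/n$, the rate does not show how closely the efficiency bound can be approached. This depends on a different feature of the design. For a nonempty set $Z$ of design points, let
$$
Q(Z)=\sum_{i=1}^n\operatorname{dist}(x_i,Z)^{2s},\qquad \Theta=\min_Z\{|Z|+Q(Z)^2\}.
$$
Here $Q(Z)$ is the cost of clustering the design around the centers $Z$. Note that $1\le\Theta\le n$.

**Theorem 3.** *For every $n\ge2$ and every design in $[0,1]^d$,*
$$
R_N-\frac1{n+2}\ \asymp\ R-\frac1{n+2}\ \asymp\ \Delta\ \asymp\
\begin{cases}\Theta/n^2,&\text{if }\Theta\le n/(2D),\\[2pt] \Gamma,&\text{if }\Theta>n/(2D).\end{cases}
$$
*The upper bounds are attained by $\hat\sigma^2$.*

The proof is given in Appendix C. Theorem 3 identifies, within a constant factor, the price of not knowing the mean function. In the first case, it is enough to cluster the design, fit a polynomial of degree $m$ in each cluster, and use the residual mean square.

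We can now say exactly which designs allow efficient estimation. Partition $\mathbb R^d$ into a grid of half-open cubes of side $n^{-1/(4s)}$, and let $N_n$ be the number of cubes that contain a design point.

**Theorem 4.** *For any sequence of designs, the following are equivalent:* (a) $N_n=o(n)$; (b) $nR\to1$; (c) $nR_N\to1$. *When they hold, for every $g\in\mathcal G$ and every error law allowed in (2),*
$$
\sqrt n(\hat\sigma^2-\sigma^2)\xrightarrow{\mathcal D}N\{0,(\gamma_4-1)\sigma^4\}.
$$

The proof is given in Appendix D. Tong, Ma and Wang [20] observed that the efficiency bound does not depend on the covariate distribution. Theorem 4 shows that its attainability depends on the design through a single count. If $d<4s$, condition (a) holds for every sequence of designs, so no spacing or density assumption is needed. If $d=4s$, the regular grid allows root-$n$ estimation but not efficient estimation.

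## 5. Random designs

Now let the design points be independent draws from a distribution $\mu$ on $[0,1]^d$. Then $R$ and $R_N$ are the minimax risks conditional on the design. Put $\alpha=\min(s,1)$ and
$$
\psi_n=\max\{n^{-1},\ n^{-4(s+\alpha)/(d+4\alpha)}\}.
$$

**Theorem 5.** (i) *For every distribution $\mu$, we have $\mathrm E\Gamma\le C\psi_n$, where $C$ does not depend on $\mu$.*

(ii) *If $\mu$ has a density bounded by $M$, then $\Pr(\Gamma\le t\psi_n)\le C_Mt$ for $0<t<1$. Hence $R$ and $R_N$ are of exact order $\psi_n$, both in probability and in expectation.*

The proof is given in Appendix E. By part (i) and Theorems 1 and 2, the unconditional mean squared error of $\hat\sigma^2$ is $O(\psi_n)$ uniformly over all $\mu$. This holds even if the conditional error law depends on the covariate, provided that it has mean zero, constant variance and bounded fourth moment.

The upper bounds in [1, 4] require a density bounded above and away from zero. Part (i) removes both conditions, as well as the existence of a density. Combined with the lower bound of [1], it shows that for $s>1$ and $d>4s$ the minimax exponent in Robins' problem is $4(s+1)/(d+4)$ when nothing at all is assumed about $\mu$.

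The lower bound of [1] for the unconditional risk is $c\psi_ne^{-C\sqrt{\log n}}$, and it uses error laws that vary with the covariate. Part (ii) has no such factor and holds for normal errors. However, it concerns the conditional risk, in which the least favorable $g$ may depend on the design, so it does not sharpen their unconditional bound.

## 6. Examples

*Regular grids.* On a grid, a bump of radius $cn^{-1/d}$ shows that $\rho_i\ge cn^{-s/d}$. If $|Z|=p\le cn$, then half of the grid points are at distance at least $cp^{-1/d}$ from $Z$, so $Q(Z)\ge cnp^{-2s/d}$. Conversely, every design satisfies the bound (3) in Appendix B, and has a set of at most $p$ centers with $Q(Z)\le Cnp^{-2s/d}$. Theorems 2 and 3 therefore give, for the grid,
$$
R-\frac1{n+2}\asymp\begin{cases}n^{-8s/(4s+d)},&d\le4s,\\ n^{-4s/d},&d>4s,\end{cases}
$$
and no design is worse by more than a constant factor. For $d=1$ the first line is the order found in [11]. With $s=2$ it equals $n^{-16/9}$, whereas both estimators compared in [20] have second order terms of order $n^{-3/2}$.

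*One dimension.* Suppose that the design points are distinct and $n\ge m+2$. Let $h_{ij}$ be the distance from $x_i$ to its $j$th nearest neighbor. Then
$$
\rho_i\asymp h_{i1}\cdots h_{im}\,h_{i,m+1}^{\,s-m}.
$$
For the lower bound, multiply the polynomial vanishing at the $m$ nearest neighbors by a bump of radius $h_{i,m+1}$. For the upper bound, suppose that $g$ vanishes at the $m+1$ nearest neighbors. Rolle's theorem gives $|g^{(m)}|\le Ch_{i,m+1}^{s-m}$ within distance $h_{i,m+1}$ of $x_i$, and Lagrange's remainder formula gives the claim.

*Triples.* Let $1<s\le2$, $d>4s$ and $h=n^{-1/(4s)}$. Place a triple of diameter $h$ at each site of a grid with $n/3$ sites. If the triples are collinear and equally spaced, second differences give $\rho_i\le Ch^s$, so $R\asymp1/n$. If they are equilateral, an affine function times a bump gives $\rho_i\ge chn^{-(s-1)/d}$, so
$$
nR\ge cn^{(s-1)(1/s-4/d)}\to\infty .
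$$
The pairwise distances in the two designs agree within a constant factor. When $s>1$, the orders of magnitude of these distances therefore do not determine the minimax rate.

All of our results take $s$ as known, and we have not sought sharp constants. Those inherited from the finiteness principle can be large in high dimension.

## Appendix A: Proof of Theorem 1

Let $\mathbf g\in K$ be the mean vector, $\boldsymbol\varepsilon$ the error vector and $v=\operatorname{var}(\varepsilon^2)$. Write $\hat\sigma_P^2-\sigma^2=U_0+U_1+U_2+U_3+U_4$, where
$$
U_0=\frac1n\sum_i(\varepsilon_i^2-\sigma^2),\qquad U_1=\sum_i\Big(\frac{P_{ii}}r-\frac1n\Big)(\varepsilon_i^2-\sigma^2),
$$
$$
U_2=\frac1r\sum_{i\ne j}P_{ij}\varepsilon_i\varepsilon_j,\qquad U_3=\frac2r\,\mathbf g^TP\boldsymbol\varepsilon,\qquad U_4=\frac{|P\mathbf g|^2}r .
$$
We have $\mathrm E(U_0U_j)=0$ for $j\ge1$. For $j=1$ this follows from $\operatorname{tr}P=r$, for $j=3$ from $P\mathbf 1=0$, and for $j=2,4$ from centering and independence. This proves the equality.

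Since $\sum_{i,j}P_{ij}^2=r$ and $r^2/n\le\sum_iP_{ii}^2\le r$, we have, with $b=b(P)$,
$$
\mathrm EU_1^2\le v\Big(\frac1r-\frac1n\Big),\quad \mathrm EU_2^2\le2\sigma^4\Big(\frac1r-\frac1n\Big),\quad \mathrm EU_3^2\le\frac{4\sigma^2b}{r^2},\quad U_4^2\le\frac{b^2}{r^2}.
$$
As $1\le r\le n-1$, we have $1/(2r^2)\le1/r-1/n$. Hence $b/r^2\le(1+b^2)/(2r^2)\le\Delta(P)$. The inequality now follows from $1\le\sigma^2\le\sigma^4\le v/(\gamma_0-1)$.

For the last assertion, the same bounds hold with $v$ replaced by $M$. In addition, $\sigma^4\le M$ and $\mathrm EU_0^2\le M/n$. ∎

## Appendix B: Proof of Theorem 2

We use the following theorem of Fefferman; see [5] for integer $s$ and [6] for general $s$. For $s\le1$ it reduces to the elementary extension theorem for Hölder functions.

**Finiteness principle.** *There are $k^\#$ and $A^\#$, depending only on $(s,d)$, with the following property. Let $E\subset\mathbb R^d$ be finite and $f:E\to\mathbb R$. Suppose that on each subset of at most $k^\#$ points, $f$ agrees with a function of norm $\|\cdot\|_s\le1$. Then $f$ agrees on $E$ with a function of norm at most $A^\#$.*

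We shall also use Taylor's bound: if $g\in\mathcal G$ and $p$ is its Taylor polynomial of degree $m$ at $z$, then $|g(x)-p(x)|\le C|x-z|^s$. Two lemmas precede the proof.

**Lemma 1.** *For the class $\mathcal G$ and every design, $K$ is $(k^\#+1,2A^\#)$-local, and*
$$
\Gamma\le C\max(n^{-1},n^{-4s/d}). \tag{3}
$$

*Proof.* The set $K_0$ of mean vectors with $\|g_0\|_s\le L$ is convex and symmetric, and it is compact by the Arzelà–Ascoli theorem. Suppose that $\mathbf u_S\in K_S$ whenever $|S|\le k^\#+1$. Then $u_i=u_j$ if $x_i=x_j$, so $f(x_i)=u_i-u_1$ is well defined. For $|S|\le k^\#$, the hypothesis applied to $S\cup\{1\}$ shows that $f$ agrees on $\{x_i:i\in S\}$ with a function $g_0-g_0(x_1)$ of norm at most $2L$. The finiteness principle gives $\mathbf u\in2A^\#K$.

Since $\rho_i\le2L$, it suffices to prove (3) for $n\ge2D$. Divide $[0,1]^d$ into $N^d$ equal cubes, where $N=\lfloor(n/(2D))^{1/d}\rfloor$. Any $D+1$ observations in one cube satisfy a nontrivial relation $\sum_ja_jp(x_j)=0$ for all polynomials $p$ of degree at most $m$. Normalize it so that $a_i=\max_j|a_j|=1$ for some $i$. Taylor's bound then gives $\rho_i\le CN^{-s}$.

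Thus at most $D$ observations in each cube have $\rho_i>CN^{-s}$. Hence $\rho_{(\lceil n/2\rceil)}\le Cn^{-s/d}$, which proves (3). ∎

**Lemma 2.** *Let $K$ be $(\kappa,A)$-local.*

(i) *If $|u_i|\le\rho_i/(A\kappa)$ for all $i$, then $\mathbf u\in K$.*

(ii) *For each $k$ and each $t>A\rho_{(k)}$, there is a contrast projection with rank $r\ge k/(2\kappa)$ and $b(P)\le rt^2$.*

*Proof.* (i) Each vector $A\kappa u_i\mathbf e_i$ belongs to $K$, and so does zero. By convexity, $\sum_{i\in S}Au_i\mathbf e_i\in K$ whenever $|S|\le\kappa$. Locality gives $A\mathbf u\in AK$.

(ii) Let $I$ be a set of $k$ indices with $\rho_i\le\rho_{(k)}$. For $i\in I$ we have $t\mathbf e_i\notin AK$. By locality, $(t\mathbf e_i)_S\notin K_S$ for some $S$ with $|S|\le\kappa$. The set $K_S$ is closed, convex and symmetric. Separation therefore gives a vector $\mathbf v^{(i)}$ supported on $S$ such that
$$
v^{(i)}_i=1,\qquad \sup_{\mathbf u\in K}|\mathbf u^T\mathbf v^{(i)}|<t .
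$$
Since $K$ contains $\mathbb R\mathbf 1$, this vector is orthogonal to $\mathbf 1$.

These vectors may overlap, and their other entries may be very large, so we select a subfamily. Join distinct $i,j\in I$ if $v^{(i)}_j\ne0$ or $v^{(j)}_i\ne0$. The resulting graph has at most $(\kappa-1)k$ edges. By Turán's theorem, it has an independent set $I'$ of size $r\ge k/(2\kappa)$.

Let $V$ be the matrix with columns $\mathbf v^{(i)}$, $i\in I'$. Its rows indexed by $I'$ form an identity matrix, so all eigenvalues of $V^TV$ are at least one. Hence $P=V(V^TV)^{-1}V^T$ is a contrast projection of rank $r$, and
$$
|P\mathbf u|^2\le|V^T\mathbf u|^2\le rt^2\qquad\text{for all }\mathbf u\in K. \qquad ∎
$$

*Proof of Theorem 2.* (i) Lemma 2(ii) gives $n^{-1}+\Delta\le2\kappa/k+A^4\rho_{(k)}^4$ for every $k$. The proof of Theorem 1 applies to any $K$, so $R\le C\Gamma$. The estimator $T=0$ gives $R\le1/(\gamma_0-1)$.

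For the lower bound, put $\delta=\min(1,\Gamma)/2$ and $J=\{i:\rho_i^4<\delta\}$. If $J$ is nonempty, then $2\delta\le\Gamma\le1/|J|+\delta$. Thus $|J|\le1/\delta$ in all cases. Let $\lambda=c_0\delta^{1/4}$ with $c_0\le1/2$ small, and let $\xi,\xi_1,\dots,\xi_n$ be independent random signs. Consider two hypotheses.

- $H_0$: the errors are $N(0,1)$, and the $i$th mean is $\lambda\xi_i$ for $i\notin J$ and zero for $i\in J$.
- $H_1$: the mean is zero, and the errors are distributed as $\zeta+\lambda\xi$, where $\zeta\sim N(0,1)$ is independent of $\xi$.

By Lemma 2(i), the mean vector under $H_0$ lies in $K$ if $c_0\le1/(A\kappa)$. Under $H_1$, $\sigma^2=1+\lambda^2$ and $\gamma_4\in[5/2,3]$. Under both hypotheses, $\operatorname{var}(\varepsilon^2)\le8$.

The two laws of $\mathbf y$ are product measures that differ only in the coordinates in $J$. Their chi-squared divergence is
$$
\cosh(\lambda^2)^{|J|}-1\le\exp(c_0^4/2)-1 .
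$$
Their total variation distance is therefore at most $1/2$, and Le Cam's two-point bound gives $R\ge c\lambda^4\ge c\min(1,\Gamma)$.

(ii) By Lemma 1, part (i) applies and $\Gamma\le C$. It remains to show that $R_N\ge c\delta$. We use moment matching, as in [22].

Fix an integer $q\ge2\max\{1,d/(4s)\}$, so that $n\delta^{q/2}\le C$ by (3). Gauss–Hermite quadrature provides a bounded variable $\xi$ whose first $2q-1$ moments are those of $N(0,1)$. Use this variable in $H_0$. For small $c_0$, the mean vector still lies in $K$. In $H_1$, take the errors to be $N(0,1+\lambda^2)$.

Let $\mathrm{He}_j$ be the Hermite polynomials. The density of $\zeta+\lambda\xi$ relative to $N(0,1)$ is $\sum_j\lambda^j\mathrm E(\xi^j)\mathrm{He}_j/j!$. That of $N(0,1+\lambda^2)$ is the same series with $\mathrm E(\zeta^j)$ in place of $\mathrm E(\xi^j)$. Their squared distance in $L_2\{N(0,1)\}$ is
$$
\sum_{j\ge2q}\frac{\lambda^{2j}(\mathrm E\xi^j-\mathrm E\zeta^j)^2}{j!}\le C\lambda^{4q},
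$$
because $\xi$ is bounded, $(\mathrm E\zeta^j)^2\le j!$ and $\lambda\le1/2$.

The coordinates outside $J$ thus contribute at most $Cn\lambda^{2q}\le Cc_0^{2q}$ to the total variation distance. By Pinsker's inequality, those in $J$ contribute at most $(|J|\lambda^4)^{1/2}\le c_0^2$. For small $c_0$ the sum is at most $1/2$, and so $R_N\ge c\lambda^4\ge c\delta$. ∎

## Appendix C: Proof of Theorem 3

The lower bound has three steps. We construct a random mean vector with squared length at least $c\Theta^{1/2}$ that cannot be reliably detected. We then show that its possible presence reduces the Fisher information for $\log\sigma$. Finally, we convert the lost information into risk.

Write $B(x,h)$ for a closed ball. Fix a smooth function $\chi:\mathbb R^d\to[0,1]$ that equals one for $|x|\le1/8$ and vanishes for $|x|\ge1/2$. The radii in the next proof are adapted from work on facility location [13, 2], and the prior with random signs is standard in signal detection [12].

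**Lemma 3.** *There is a finitely supported random vector $\boldsymbol\theta$, with $3\boldsymbol\theta\in K$ and constant squared length $S=|\boldsymbol\theta|^2$, such that*
$$
S^2\ge c\Theta\qquad\text{and}\qquad \mathrm E\exp(\boldsymbol\theta^T\boldsymbol\theta')\le2,
$$
*where $\boldsymbol\theta'$ is an independent copy.*

*Proof.* Let $\nu$ count design points with multiplicity. For $0<\tau\le1$, define
$$
h(x)=\inf\{h>0:h^{2s}\nu(B(x,h))\ge\tau\},\qquad H(\tau)=\sum_ih(x_i)^{2s}.
$$
The infimum is attained, and inclusion of balls gives $|h(x)-h(x')|\le|x-x'|$. At design points, $\tau/n\le h(x_i)^{2s}\le\tau$. For $\tau\le\tau'$ we have $H(\tau)\le H(\tau')\le(\tau'/\tau)H(\tau)$, so $H$ is continuous. Since $H(1)\ge1$, we can fix $\tau$ with $\tau H(\tau)=1$. Write $H=H(\tau)$.

We first show that $\Theta\le CH^2$. Visit the design points in increasing order of $h$, and select $z$ if its distance from every previously selected point exceeds $2h(z)$. Let $Z$ be the selected set. Then $\operatorname{dist}(x_i,Z)\le2h(x_i)$ for all $i$, so $Q(Z)\le4^sH$. Moreover, the balls $B(z,h(z))$, $z\in Z$, are disjoint.

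Every design point $x$ in such a ball satisfies $h(x)\ge h(z)/2$. Otherwise $x$ was visited before $z$, and some point $z'$ selected before $z$ satisfies $|x-z'|\le2h(x)<h(z)$. This gives $|z-z'|<2h(z)$, a contradiction. Each ball therefore contributes at least $4^{-s}\tau$ to $H$. Hence $|Z|\le4^sH/\tau=4^sH^2$, and $\Theta\le CH^2$.

Next we construct disjoint bumps. Let $\mathcal N$ be a maximal set of design points for which the balls $B(z,h(z)/20)$ are disjoint. For each design point $x$ there is $z\in\mathcal N$ with $|x-z|\le\{h(x)+h(z)\}/20$. The Lipschitz property then gives $|x-z|\le h(z)/8$ and $h(x)\le9h(z)/8$. Consequently,
$$
\sum_{z\in\mathcal N}h(z)^{2s}\,\nu(B(z,h(z)/8))\ge cH. \tag{4}
$$
If $B(z,h(z)/2)$ meets $B(z',h(z')/2)$, then $h(z')/h(z)\in[1/3,3]$. By a comparison of volumes, each of these balls with center in $\mathcal N$ meets at most $C$ others. Greedy coloring gives a subset $\mathcal N'$ for which they are disjoint and (4) still holds with a smaller $c$.

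For $z\in\mathcal N'$, let
$$
g_z(x)=c_0h(z)^s\chi\{(x-z)/h(z)\},\qquad a_z=\sum_ig_z(x_i)^2 .
$$
Let $\boldsymbol\theta$ be the vector of values of $\sum_z\xi_zg_z$ at the design points, where the $\xi_z$ are independent random signs. The supports are disjoint and $h(z)\le1$, so this function has norm at most $Cc_0$. Choose $c_0$ so that $Cc_0\le L/3$ and $4^sc_0^2\le1$.

Now $S=\sum_za_z\ge cH$ by (4), which gives $S^2\ge c\Theta$. On the support of $g_z$ we have $h(z)\le2h(x)$, so $S\le H$. The definition of $h(z)$ gives $\{h(z)/2\}^{2s}\nu(B(z,h(z)/2))<\tau$, so $a_z\le\tau$. Therefore $\sum_za_z^2\le\tau H=1$, and
$$
\mathrm E\exp(\boldsymbol\theta^T\boldsymbol\theta')=\prod_z\cosh a_z\le e^{1/2}<2. \qquad ∎
$$

For a density $f$ on $\mathbb R^n$, let $\mathcal I(f)=\int\{n+\mathbf w^T\nabla\log f(\mathbf w)\}^2f(\mathbf w)\,d\mathbf w$. This is the Fisher information for $t$ in the scale family $e^{-nt}f(e^{-t}\mathbf y)$.

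**Lemma 4.** *Let $\varphi$ be the standard normal density on $\mathbb R^n$, and let $\varphi_1=\mathrm E\varphi(\cdot-\boldsymbol\theta)$ with $\boldsymbol\theta$ as in Lemma 3. Then $f=(\varphi+\varphi_1)/2$ satisfies*
$$
\mathcal I(f)\le2n+S/2-S^2/6 .
$$

*Proof.* Direct calculation gives $\mathcal I\{\varphi(\cdot-\mathbf u)\}=2n+|\mathbf u|^2$. By convexity of Fisher information, $\mathcal I(\varphi_1)\le2n+S$.

Put $\Lambda=\varphi_1/\varphi=\mathrm E_{\boldsymbol\theta}\exp(\boldsymbol\theta^T\mathbf w-S/2)$. The score of $f$ is the average of the scores of $\varphi$ and $\varphi_1$ with weights $1/(1+\Lambda)$ and $\Lambda/(1+\Lambda)$. These two scores differ by $\mathbf w^T\nabla\Lambda/\Lambda$. Hence
$$
\frac{\mathcal I(\varphi)+\mathcal I(\varphi_1)}2-\mathcal I(f)=\frac12\int\frac{(\mathbf w^T\nabla\Lambda)^2}{\Lambda(1+\Lambda)}\,\varphi\ \ge\ \frac{\big\{\int(\mathbf w^T\nabla\Lambda)\varphi\big\}^2}{2\int\Lambda(1+\Lambda)\varphi},
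$$
by the Cauchy–Schwarz inequality. The two integrals on the right are
$$
\int(\mathbf w^T\nabla\Lambda)\varphi=\mathrm E\int\boldsymbol\theta^T\mathbf w\,\varphi(\mathbf w-\boldsymbol\theta)\,d\mathbf w=S,\qquad \int\Lambda(1+\Lambda)\varphi=1+\mathrm Ee^{\boldsymbol\theta^T\boldsymbol\theta'}\le3 .
$$
The result follows. ∎

The last lemma is a form of the van Trees inequality [8]; see [9] for its use in second order minimax theory.

**Lemma 5.** *For $0\le t\le M$, let $f_t$ be the density of $\mathbf y$ when the errors are $N(0,e^{2t})$ and the mean vector has a prior on $K$, which may depend on $t$. Suppose that $f_t$ is continuously differentiable in $t$, and that its score has mean zero and variance at most $I$. Then*
$$
R_N\ge\frac{2}{4+4\pi^2/M^2+I}.
$$

*Proof.* Give $t$ the density $w(t)=(2/M)\sin^2(\pi t/M)$, whose Fisher information is $4\pi^2/M^2$. Let $T$ have finite maximum risk, and put
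$$
U=Te^{-2t}-1,\qquad V=-2+w'/w+\partial_t\log f_t .
$$
Integration by parts in $t$ gives
$$
\mathrm E(UV)=\iint(T-e^{2t})\,\partial_t(e^{-2t}wf_t)\,dt\,d\mathbf y=2 .
$$
Also $\mathrm EV^2\le4+4\pi^2/M^2+I$. The normalized loss in (2) is $U^2/2$, so the Cauchy–Schwarz inequality completes the proof. ∎

*Proof of Theorem 3.* First take the mean function to be a constant with distribution $N\{0,(e^{2M}-e^{2t})/n\}$. The law of $\bar y$ is then free of $t$, and Lemma 5 applies with $I=2(n-1)$. Letting $M\to\infty$ gives $R_N\ge1/(n+1)$.

Next take $M=1$, and let the mean vector be $0$ or $e^t\boldsymbol\theta$ with equal probabilities. Both lie in $K$. Then $f_t(\mathbf y)=e^{-nt}f(e^{-t}\mathbf y)$, where $f$ is the finite normal mixture of Lemma 4. Lemma 5 gives
$$
R_N\ge\frac1{n+2-\omega},\qquad \omega=\frac{S^2}{12}-\frac S4-2\pi^2 .
$$
The denominator is positive because $\mathcal I(f)\ge0$. Combining the two bounds with Lemma 3, we obtain for every design
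$$
R_N-\frac1{n+2}\ge\frac{\max(1,\omega)}{(n+2)^2}\ge\frac{cS^2}{n^2}\ge\frac{c\Theta}{n^2}. \tag{5}
$$

In the other direction, Theorem 1 and the inequality $\Delta\ge1/n^2$ give
$$
R_N-\frac1{n+2}\le R-\frac1{n+2}\le C\Delta. \tag{6}
$$

Suppose that $\Theta\le n/(2D)$, and let $Z$ attain $\Theta$. Assign each observation to a nearest point of $Z$. Let $P$ project onto the orthogonal complement of the vectors that are polynomial of degree at most $m$ on each cluster. Then $P\mathbf 1=0$ and $n-r\le D|Z|\le n/2$. Taylor's bound gives $b(P)\le CQ(Z)$. Hence $\Delta\le C\Theta/n^2$, and (5) and (6) prove the first case.

Suppose instead that $\Theta>n/(2D)$. Then (5) gives $R_N-1/(n+2)\ge c/(n+2)$, and therefore $R_N-1/(n+2)\ge cR_N$. Theorem 2 gives $R_N\ge c\Gamma$ and $\Delta\le C\Gamma$. Together with (6), this proves the second case. ∎

## Appendix D: Proof of Theorem 4

By (5) and Theorem 3, each of (b) and (c) is equivalent to $\Theta=o(n)$. Put $h=n^{-1/(4s)}$.

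Assume (a). Divide each occupied cube into $j^d$ equal cubes, and choose one design point from each of these that is occupied. The resulting set satisfies $|Z|\le j^dN_n$ and $Q(Z)\le Cn(h/j)^{2s}=C\sqrt n\,j^{-2s}$. Thus $\limsup\Theta/n\le Cj^{-4s}$ for every $j$, and $\Theta=o(n)$.

Conversely, let $Z$ attain $\Theta$. The design points within distance $h$ of $Z$ occupy at most $3^d|Z|$ cubes. At most $Q(Z)/h^{2s}$ design points are farther away. Hence $N_n\le3^d\Theta+\sqrt{n\Theta}$, and $\Theta=o(n)$ implies (a).

Under these conditions $\Delta=o(1/n)$. Theorem 1 then gives $\hat\sigma^2=n^{-1}\sum_i\varepsilon_i^2+o_p(n^{-1/2})$, and the central limit theorem applies. ∎

## Appendix E: Proof of Theorem 5

The upper bound uses a close pair corrected by local polynomial interpolation, an idea due to [1, 4]. The new point is Lemma 6, which shows that such configurations occur often enough under every distribution.

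We need the following bound of Warren [23] and Pollack and Roy [15]. For $N\ge d$ real polynomials of degree at most $m+1$ on $\mathbb R^d$, the vector of their signs takes at most $CN^d$ values in $\{-1,0,1\}^N$, where $C$ depends only on $(m,d)$. Let $D'$ be the dimension of the space of polynomials of degree at most $m+1$.

**Lemma 6.** *Let $X,X',Z_1,\dots,Z_{D'}$ be independent with any common distribution on $\mathbb R^d$, and let $0<\eta\le1$. With probability at least $c\eta^d$, there are numbers $|a_j|\le\eta$ such that*
$$
p(X)-p(X')=\sum_ja_jp(Z_j)\quad\text{for all polynomials $p$ of degree at most }m+1. \tag{7}
$$

*Proof.* Let $\phi(x)\in\mathbb R^{D'}$ be the vector of monomials, and let $\Phi$ be the matrix with columns $\phi(Z_j)$. Define
$$
\mathcal T=\{x:\phi(x)\in\Phi[-1,1]^{D'}\}.
$$
The $D'+1$ vectors $\phi(X),\phi(Z_1),\dots,\phi(Z_{D'})$ are linearly dependent. So one of them is a combination of the others with coefficients in $[-1,1]$. By exchangeability, $\Pr(X\in\mathcal T)\ge1/(D'+1)$.

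Condition on the $Z_j$, and put $F(x)=\Phi^+\phi(x)$, where $\Phi^+$ is the Moore–Penrose inverse. The coordinates of $F$ are polynomials of degree at most $m+1$. On $\mathcal T$ we have $\phi=\Phi F$ and $|F|\le\sqrt{D'}$.

Partition $\mathcal T$ according to the signs of the polynomials $F_j-l\eta$, for $1\le j\le D'$ and integers $|l|\le\lceil\sqrt{D'}/\eta\rceil$. There are at most $C\eta^{-d}$ classes. If $X$ and $X'$ lie in the same class, then (7) holds with $a_j=F_j(X)-F_j(X')$. By the Cauchy–Schwarz inequality, this event has conditional probability at least
$$
c\eta^d\,\Pr(X\in\mathcal T\mid Z_1,\dots,Z_{D'})^2 .
$$
Jensen's inequality completes the proof. ∎

For the lower bound we need functions that vanish at all design points but one. Products of linear factors, which are also used in [1], lose logarithmic factors on their own. We avoid the loss by also using a single affine function.

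**Lemma 7.** *Let $d>4s$ and $\ell=n^{-1/d}$. If $\mu$ has a density bounded by $M$, then $\Pr(\rho_1\le\eta^\alpha\ell^s)\le C_M\eta^d$ for $0<\eta\le1$.*

*Proof.* Condition on $x_1$. Let $h_j$ be its distance to its $j$th nearest neighbor, with $h_j=\infty$ if $j\ge n$. If $s\le1$, a bump gives $\rho_1\ge ch_1^s$, and the claim follows from $\Pr(h_1\le t)\le C_Mnt^d$.

Let $s>1$ and $k=\lfloor s\rfloor$. For $1\le j\le k$ and points $w_1,\dots,w_j$ in the unit ball, let $w_*$ be the point of their affine hull nearest to zero. Define
$$
\Pi(w_1,\dots,w_j)=\max\Big\{\prod_l|w_l|,\ |w_*|\Big\},
$$
and put $\Pi=1$ when $j=0$. We claim that, for independent uniform points in the unit ball,
$$
\Pr(\Pi\le t)\le Ct^d\qquad\text{for all }t>0. \tag{8}
$$

This is trivial for $j=0$. Otherwise, let $\varsigma$ be the smallest distance from one of the directions $w_l/|w_l|$ to the linear span of the others. It is independent of the lengths $|w_l|$. Each such span has codimension at least $d-j+1\ge2$, so $\mathrm E\varsigma^{-1}<\infty$.

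An affine combination has a coefficient of size at least $1/j$, so $|w_*|\ge\varsigma\min_l|w_l|/j$. On the event that $w_1$ is shortest, we therefore have $\Pi\ge|w_1|Y/j$, where $Y=\max(\varsigma,\prod_{l\ge2}|w_l|)$ is independent of $|w_1|$. By symmetry,
$$
\Pr(\Pi\le t)\le j(jt)^d\,\mathrm EY^{-d}\le Ct^d\,\mathrm E\varsigma^{-1}\prod_{l\ge2}\mathrm E|w_l|^{-(d-1)}\le Ct^d .
$$
This proves (8).

Now put $h=\min(\ell,h_{k+1})$. Write the other design points in the open ball of radius $h$ about $x_1$ as $x_1+hw_l$, $l=1,\dots,j$, where $j\le k$. If $j\ge1$, consider the polynomials
$$
\prod_l\frac{(w_l-w)^Tw_l}{|w_l|}\qquad\text{and}\qquad\frac{(w_*-w)^Tw_*}{|w_*|}
$$
in $w$, which are defined almost surely. Both have bounded coefficients and vanish at every $w_l$. One of them, say $p$, satisfies $p(0)=\Pi$. If $j=0$, take $p=1$. The function $ch^s(\chi p)\{(x-x_1)/h\}$ belongs to $\mathcal G$ and vanishes at all other design points. Hence $\rho_1\ge ch^s\Pi$.

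The event $\rho_1\le\eta\ell^s$ thus implies $\Pi\le C\eta(\ell/h)^s$. When $h=\ell$, take a union bound over $j$-tuples of design points. When $h<\ell$, take one over $(k+1)$-tuples whose last member is at distance $h$ from $x_1$. By (8), the probability is at most
$$
C\sum_{j=0}^k(Mn\ell^d)^j\eta^d+C(Mn)^{k+1}\int_0^\ell h^{d(k+1)-1}\,\eta^d\Big(\frac\ell h\Big)^{sd}dh\ \le\ C_M\eta^d,
$$
since $n\ell^d=1$ and $k+1>s$. ∎

*Proof of Theorem 5.* If $d\le4s$, both parts follow from $1/n\le\Gamma\le C/n$. Let $d>4s$, and put $\ell=n^{-1/d}$ and $\eta=n^{-(d-4s)/\{d(d+4\alpha)\}}$. Then
$$
\frac1{n\eta^d}=\eta^{4\alpha}\ell^{4s}=\psi_n .
$$

(i) Let $G=D'+2$. Since $\Gamma\le C$, we may assume that $n\ge2G$. Partition $[0,1]^d$ into at most $n/(2G)$ cubes of diameter at most $C\ell$, and condition on the cube that contains each design point. Using only this information, form at least $n/(2G)$ disjoint groups of $G$ observations, each group lying in one cube. The groups are conditionally independent, and the points within each group are independent and identically distributed. By Lemma 6, each group satisfies (7) with probability at least $c\eta^d$.

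Consider a group that satisfies (7). Applying (7) to the coordinates of $x-X'$ gives $|X-X'|\le C\eta\ell$. Suppose that $g\in\mathcal G$ vanishes at $X'$ and at every $Z_j$, and let $p$ be its Taylor polynomial at $X'$. Then $p(X')=0$ and $|p(Z_j)|\le C\ell^s$, so (7) gives $|p(X)|\le C\eta\ell^s$. Therefore
$$
|g(X)|\le C\eta\ell^s+C(\eta\ell)^s\le C\eta^\alpha\ell^s .
$$
Each such group thus contains an observation with $\rho_i\le C\eta^\alpha\ell^s$.

Let $W$ be the number of such groups. Using $\Gamma\le C$ when $W=0$, we obtain $\Gamma\le C/(W+1)+C\psi_n$. The variable $W$ stochastically dominates a binomial variable with mean at least $cn\eta^d$. Hence $\mathrm E(W+1)^{-1}\le C/(n\eta^d)=C\psi_n$, which proves (i).

(ii) If $\Gamma\le t\psi_n$ with $t<1$, then at least $1/(t\psi_n)$ observations satisfy $\rho_i\le\psi_n^{1/4}=\eta^\alpha\ell^s$. By Lemma 7, the expected number of such observations is at most $C_Mn\eta^d=C_M/\psi_n$. Markov's inequality gives $\Pr(\Gamma\le t\psi_n)\le C_Mt$. The statements about $R$ and $R_N$ follow from part (i) and Theorem 2. ∎
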